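\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\aff}{\mathbb{A}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
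\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\End}{\mathrm{End}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wt}{wt}

\title[Galois images and Zilber--Pink in several parameters]{Open Galois images and the Zilber--Pink conjecture for degenerating families in several parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A \to Y$ be a family of principally polarized abelian varieties of dimension $g$ with big monodromy, defined over a number field. Suppose that $Y$ is affine, of any dimension, and that the family acquires toric rank at least $3$ at infinity. We prove that, outside a proper closed subset, every point whose $\ell$-adic Galois image fails to be open in $\GSp_{2g}$ has height bounded by a polynomial in its degree. We deduce the Zilber--Pink conjecture for $Y$ when $\dim Y \leq g - 2$: the complex fibers whose Mumford--Tate group is smaller than $\GSp_{2g}$ lie over a proper Zariski closed subset. Both results apply to explicit families of hyperelliptic Jacobians with arbitrarily many parameters.
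\end{abstract}

\maketitle

\section{Introduction} \label{S1}

Fix a number field $K \subset \cc$, a smooth, geometrically irreducible, quasi-projective variety $Y$ over $K$ of dimension $r \geq 1$, and a principally polarized abelian scheme $A \to Y$ of relative dimension $g$. We say that the family has \textit{big monodromy} if the image of $\pi_1(Y(\cc))$ in $\Sp_{2g}(\zz)$ is Zariski dense in $\Sp_{2g}$. For $s \in Y(\bar{K})$, let $G_{\ell, s} \subseteq \GSp(T_{\ell}(A_s))$ be the image of $\Gal(\bar{K} / K(s))$. We call $s$ \textit{exceptional} if $G_{\ell, s}$ is not open; this does not depend on the prime $\ell$ (\cite[Theorem 4.3]{LP}). The \textit{Hodge locus} is the set of $s \in Y(\cc)$ for which the Mumford--Tate group of $A_s$ is not $\GSp_{2g}$. It is a countable union of subvarieties defined over $\bar{K}$, it contains every point with $\End(A_s) \neq \zz$, and its algebraic points are exceptional by \cite{DelHodge}.

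Assume that the monodromy is big. When $r = 1$, Cadoret and Tamagawa \cite{CT} proved that there are only finitely many exceptional points of bounded degree. Their proof rests on theorems of Faltings applied to covers of $Y$, and for $r \geq 2$ the general substitute, Hilbert's irreducibility theorem, only confines the exceptional rational points to a thin set. For the Jacobians of $y^2 = f(x)(x - \lambda)$ and $y^2 = f(x)(x - \lambda)(x - \lambda')$, Zarhin \cite{Zar1, Zar2} and Yelton \cite{Yel} gave criteria for a given fiber not to be exceptional. Yelton's criteria come from primes at which the Jacobian acquires a toric part.

Much more is expected. Proper special subvarieties of the moduli space $\mathcal{A}_g$ have codimension at least $g - 1$. The Zilber--Pink conjecture \cite{PinkZP} therefore predicts that for $r \leq g - 2$ the whole Hodge locus, with no bound on degrees, is not Zariski dense. The missing ingredient is a lower bound for Galois orbits. For curves, Andr\'{e}'s method of $G$-functions \cite[Chapter X]{AndG} has supplied such bounds in several situations. These include curves with a totally degenerate fiber (Daw and Orr \cite{DO}; see also Urbanik \cite{Urb}), and recently all Hodge generic curves in $\mathcal{A}_2$ \cite{OAI} and in $Y(1)^3$ \cite{Pap}. In higher dimension the known results concern CM points \cite{Tsi}, single isogeny classes \cite{RY}, the positive-dimensional part of the Hodge locus \cite{BKU}, or subvarieties which are not defined over $\bar{\qq}$ \cite{Gen}. We know of no Hodge generic subvariety of $\mathcal{A}_g$ over $\bar{\qq}$ with $2 \leq r \leq g - 2$ for which the prediction has been verified.

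The purpose of this paper is to verify it for a class of families which contains members of every dimension $r$.

\begin{dfn} \label{dfn degenerate}
The family $A \to Y$ \textit{has toric rank at least $t$ at infinity} if there is a quasi-finite morphism $x = (x_1, \dots, x_n) : Y \to \aff^n_K$ with the following property: for every $y \in Y(\bar{K}((z)))$ at which some $x_k$ has a pole, $A_y$ has potential toric rank at least $t$.
\end{dfn}

For example, $Y$ may be an affine closed subvariety of $\mathcal{A}_g$ (with level structure) whose boundary in the Baily--Borel compactification lies in the closure of $\mathcal{A}_{g - t}$. The condition passes to subvarieties and to finite covers. We write $h(s)$ for the absolute logarithmic Weil height of $x(s)$.

\begin{thm} \label{thm main1}
Suppose that $A \to Y$ has big monodromy and toric rank at least $3$ at infinity.

a) There are a constant $c$ and a proper closed subset $Y_0 \subset Y_{\bar{K}}$, contained in the Hodge locus, such that every exceptional point $s \notin Y_0$ satisfies
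$$h(s) \leq (2[K(s) : K])^c.$$
In particular, only finitely many exceptional points of any given degree lie outside $Y_0$.

b) If $r \leq g - 2$, then the Hodge locus is a proper Zariski closed subset of $Y(\cc)$.
\end{thm}

The hypotheses hold for the following generalization of the families in \cite{Yel}.

\begin{thm} \label{thm main2}
Let $r \geq 1$, and let $\psi, f_0, f_1 \in K[x]$ satisfy $\deg \psi \geq 3$, $\deg f_0 \geq 1$ and $\deg f_1 \geq 2r - 1$. Suppose that the roots of $f_1$ and the values of $\psi$ at the roots of $f_0$, listed with multiplicity, are pairwise distinct and are not critical values of $\psi$. Put $f(x) = f_0(x) f_1(\psi(x))$. Let $J_{\lambda}$ be the Jacobian of
\begin{equation} \label{eq family}
y^2 = f(x) (\psi(x) - \lambda_1) \cdots (\psi(x) - \lambda_r),
\end{equation}
and let $Y \subset \aff^r$ be the set of $\lambda$ for which the right side is squarefree. Then both conclusions of Theorem \ref{thm main1} hold for this family.
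\end{thm}

\begin{cor} \label{cor open}
In the situation of Theorem \ref{thm main1}(b) or \ref{thm main2}, there is a dense Zariski open subset $U \subseteq Y$ such that every complex fiber over $U$ has endomorphism ring $\zz$. Suppose moreover that $2g$ is not of the form $a^k$ or $\binom{2k}{k}$ with $k \geq 3$ odd; for instance, $g$ may be odd. Then $G_{\ell, s}$ is open for every $\ell$ and every $s \in U(\bar{K})$.
\end{cor}

\begin{proof}
Take $U$ disjoint from the Hodge locus. For these values of $g$, an abelian variety with endomorphism ring $\zz$ has open $\ell$-adic images by \cite[Theorem 5.14]{PinkMT}.
\end{proof}

\begin{ex}
There is a nonzero polynomial $R(\lambda, \lambda')$ such that the genus-$7$ curve
$$y^2 = (x - 1)(x^3 - 2)(x^3 - 3)(x^3 - 4)(x^3 - \lambda)(x^3 - \lambda')$$
has open $\ell$-adic Galois images in $\GSp_{14}(\zz_{\ell})$ for all algebraic numbers $\lambda, \lambda'$ with $R(\lambda, \lambda') \neq 0$.
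\end{ex}

\begin{rmk}
We do not bound the indices of the open images. Our proof needs toric rank $3$, and for the families with $\psi(x) = x$ we obtain only the weaker result of \S\ref{S7}. A proof of the Bombieri--Lang and Vojta conjectures has been announced but not released (see \cite[\S1.4]{Tur}). We make no use of it. Those conjectures concern points of bounded degree, whereas Theorem \ref{thm main1}(b) depends on the polynomial growth in part (a).
\end{rmk}

In \cite{Yel}, toric parts are used to produce elements of the Galois image. We use the implication in reverse: if the image at $s$ is small, then all toric parts of $A_s[\ell]$ are in special position. On a suitable cover of level $\ell$, the point $s$ therefore stays away from most of the boundary, and Runge's method applies. For that method see \cite{Bom, Lev}, and for its use on modular varieties see \cite{BP, LeF}. Our use of a ratio of two invariants is the $\ell$-adic analogue of Andr\'{e}'s elimination of $2\pi i$ between two period relations.

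In higher dimension, Runge's method leaves an exceptional subvariety of the cover, and here the cover has to grow with the degree of $s$. The main new point is that this subvariety never contains an entire fiber over a fixed open subset of $Y$. Consequently each new prime $\ell$ gives a new equation for $s$, and $r$ well-chosen primes isolate it.

We construct the invariants in \S\ref{S2} and the Runge functions in \S\ref{S3}. In \S\ref{S4} we prove the height bound on an open subset. In \S\ref{S5} we finish the proof of Theorem \ref{thm main1} by the strategy of Pila and Zannier \cite{PZ}. Theorem \ref{thm main2} is proved in \S\ref{S6}, and \S\ref{S7} treats toric rank $1$.

\section{Toric parts and invariants of small Galois images} \label{S2}

Let $V$ be a symplectic space of dimension $2g$, and let $\chi$ be the similitude character of $\GSp(V)$. For $e \in V$, define $N_e \in \fsp(V)$ by $N_e(v) = \langle v, e \rangle e$. In the next two lemmas the ground field has characteristic $0$, and $\fh \subseteq \fsp(V)$ is a semisimple subalgebra acting absolutely irreducibly. Both lemmas may be proved over an algebraic closure. We write $\Pi : \End(V) \to \fh$ for the orthogonal projection with respect to the trace form.

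\begin{lemma} \label{lemma transvection}
If $N_e \in \fh$ for some $e \neq 0$, then $\fh = \fsp(V)$.
\end{lemma}

\begin{proof}
The elements $N_e$ of $\fh$ span an ideal. The space $V$ is isotypic under this ideal, and hence irreducible, because the ideal contains an element of rank $1$. An irreducible subalgebra generated by elements $N_e$ equals $\fsp(V)$ by the lemma of Kazhdan and Margulis \cite[Lemme 5.11]{DelWeil}.
\end{proof}

\begin{lemma} \label{lemma quartic}
Suppose that $\fh \neq \fsp(V)$. Then the quartic form $q(e) = \tr(\Pi(N_e)^2)$ is nonzero. It satisfies $q(\gamma e) = \chi(\gamma)^2 q(e)$ for every $\gamma \in \GSp(V)$ normalizing $\fh$, and it vanishes on the image of every $N \in \fh$ with $N^2 = 0$.
\end{lemma}

\begin{proof}
The transformation rule follows from $N_{\gamma e} = \chi(\gamma) \gamma N_e \gamma^{-1}$. If $N \neq 0$ and $N^2 = 0$, the cocharacter attached to an $\mathfrak{sl}_2$-triple through $N$ in $\fh$ preserves $q$ and acts with weight $1$ on the image of $N$. So $q$ vanishes there.

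Fix a Cartan subalgebra $\mathfrak{t} \subset \fh$, and let $v_{\pm}$ be vectors of highest and lowest weight $\pm \varpi$. The weight spaces of $\fsp(V) \cong \mathrm{Sym}^2 V$ of weights $\pm 2\varpi$ are spanned by the $N_{v_{\pm}}$. By Lemma \ref{lemma transvection} these weights do not occur in $\fh$, so $\Pi(N_{v_{\pm}}) = 0$. For $e = v_+ + v_-$ it follows that $\Pi(N_e) \in \mathfrak{t}$. For $H \in \mathfrak{t}$ we have
$$\tr(\Pi(N_e) H) = \langle He, e \rangle = 2 \varpi(H) \langle v_+, v_- \rangle.$$
Thus $\Pi(N_e)$ is dual to a nonzero multiple of $\varpi$. The trace form is positive definite on the rational span of the coroots, so $q(e) \neq 0$.
\end{proof}

\begin{dfn} \label{dfn test pair}
Let $V$ be defined over $\ff_{\ell}$, with $\ell$ odd and $g \geq 3$. A \textit{frame} is a triple $(e_1, e_2, e_3)$ of linearly independent, pairwise orthogonal vectors. A \textit{test pair} for a subgroup $\Gamma \subseteq \GSp(V)$ is a pair $(I, I')$ of $\ff_{\ell}$-valued functions on frames such that

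(i) the group $\ff_{\ell}^{\times} \Gamma$ multiplies $I$ and $I'$ by one and the same character; and

(ii) for $(\alpha, \beta) \neq (0, 0)$, the proportion of frames on which $\alpha I + \beta I'$ vanishes is at most $(2g + 10) / \ell$.

A subspace of $V$ is \textit{null} if $I$ vanishes on all frames contained in it.
\end{dfn}

By Witt's theorem, $\Sp(V)$ acts transitively on frames.

Let $B$ be a principally polarized abelian variety of dimension $g \geq 3$ over a finitely generated field $L$ of characteristic $0$. Let $v$ be a discrete valuation of $L(B[\ell])$, of residue characteristic different from $\ell$, at which $B$ is semistable. The $\ell$-torsion of the maximal torus in the reduction is a subspace $W_v \subset B[\ell]$, which we call a \textit{toric part}. By \cite[Expos\'{e} IX]{SGA7}, it is isotropic and stable under endomorphisms of $B$. Moreover, it is the reduction modulo $\ell$ of $T_{\ell}(B) \cap \mathrm{im}\, N_v$, where $N_v$ is the logarithm of a generator of the inertia action on $T_{\ell}(B) \otimes \qq_{\ell}$, and $N_v^2 = 0$.

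\begin{prop} \label{prop test pair}
Suppose that all endomorphisms of $B$ are defined over $L$ and that the $\ell$-adic Galois image of $B$ is not open in $\GSp(T_{\ell}(B))$. Then the Galois image $\Gamma \subseteq \GSp(B[\ell])$ has a test pair for which every toric part is null.
\end{prop}

\begin{proof}
Suppose first that $\End(B) \neq \zz$. Since $\End(B) / \ell$ embeds in $\End(B[\ell])$, some endomorphism $\phi$ is not scalar on $B[\ell]$. Put $I = \langle \phi e_1, e_2 \rangle$ and $I' = \langle \phi e_1, e_3 \rangle$. Condition (i) is clear, and toric parts are null because they are isotropic and $\phi$-stable. In a random frame, $e_1$ is an eigenvector of $\phi$ with probability at most $2g / \ell$. If it is not, then $\langle \phi e_1, \cdot \rangle$ is a nonzero linear form on $e_1^{\perp}$. The vector $\alpha e_2 + \beta e_3$ is uniformly distributed in $e_1^{\perp} \smallsetminus \ff_{\ell} e_1$, so it lies in the kernel with probability at most $2 / \ell$. This proves (ii).

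Now suppose that $\End(B) = \zz$. By Faltings' theorems \cite[Chapter VI]{FW}, the Lie algebra of the Galois image is reductive and absolutely irreducible. As the cyclotomic character has infinite image, this algebra is $\qq_{\ell} \oplus \fh$ with $\fh$ as in Lemma \ref{lemma quartic}. Scale $q$ so that its coefficients in a basis of $T_{\ell}(B)$ generate the unit ideal of $\zz_{\ell}$, and let $\bar{q} \neq 0$ be its reduction. Put $I = \bar{q}(e_2)$ and $I' = \bar{q}(e_3)$. The lemma gives (i), and it shows that toric parts are null, since $N_v \in \fh$. For (ii) we may assume $\beta \neq 0$. The probability that $\bar{q}(e_3) = 0$ is at most $4 / \ell$. If $\bar{q}(e_3) \neq 0$, then at most four of the $\ell - 1$ rescalings of $e_3$ make $\alpha I + \beta I'$ vanish.
\end{proof}

\section{Runge functions on level covers} \label{S3}

From here to the end of \S\ref{S5} we assume the hypotheses of Theorem \ref{thm main1}. We first prove its conclusions on some dense open subset. For that purpose we may enlarge $K$ and pass to a finite \'{e}tale cover, so we assume that $A[3]$ is constant. All endomorphisms of a fiber are then defined over its field of definition \cite{Sil}.

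Map $Y$ to a toroidal compactification of the moduli space \cite{FC} and resolve singularities. We obtain a smooth projective variety $\bar{Y} \supset Y$, whose boundary $\Delta$ has simple normal crossings, such that $A$ extends to a semiabelian scheme $\mathcal{G}$ over $\bar{Y}$ and $(1 : x_1 : \dots : x_n)$ extends to a morphism $\bar{Y} \to \proj^n$. We put $x_0 = 1$. Let $D = \sum m_i \Delta_i$, with $m_i > 0$, be the pullback of the hyperplane at infinity. It is big, since $x$ is quasi-finite. Definition \ref{dfn degenerate}, applied to an arc through a general point of $\Delta_i$, shows that $\mathcal{G}$ has toric rank at least $3$ along each $\Delta_i$.

Fix a finite morphism $(u_0 : \dots : u_r) : \bar{Y} \to \proj^r$ such that no $u_j$ vanishes on any $\Delta_i$, and let $\LL$ be the pullback of $\oo(1)$. Fix an even integer $S$ such that $\bar{Y}$ extends to a smooth scheme $\mathcal{Y}$ over $\oo_K[1/S]$ which is finite over $\proj^r$, and such that $\mathcal{G}$ extends to a semiabelian scheme over $\mathcal{Y}$. We also require that every prime $\ell \nmid S$ be unramified in $K$ and that the monodromy surject onto $\Sp_{2g}(\ff_{\ell})$; this is possible by \cite{MVW}. The letters $c$ and $C$ denote positive constants depending only on the family and on fixed choices such as these. Their values may change from line to line.

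Let $\ell \nmid S$. Let $\FF_{\ell}$ be the $\ell$-division field of the generic fiber and $V$ its group of $\ell$-torsion points, so that $\Gal(\FF_{\ell} / K(Y)) = \GSp(V)$. Given a subgroup $\Gamma$, put $\FF = \FF_{\ell}^{\Gamma}$. Let $\pi : X \to \bar{Y}$ be the normalization of $\bar{Y}$ in $\FF$, and let $M$ be its degree. It is \'{e}tale over $Y$. By Abhyankar's lemma, it is locally a quotient of a Kummer cover. Hence $X$ has quotient singularities, $\EE = \pi_* \oo_X$ is locally free, and the prime divisors above a given $\Delta_i$ are pairwise disjoint. Let $\PP_i$ be the set of these divisors, and put $\PP = \bigcup \PP_i$. If $P \in \PP$ has ramification index $e_P$ and residue degree $f_P$, its \textit{weight} is $\wt(P) = e_P f_P / M$. The weight of a subset of $\PP$ is the sum of the weights of its members.

Let $\mathcal{Z}$ and $\mathcal{X} = \mathcal{Z} / \Gamma$ be the normalizations of $\mathcal{Y}[1/\ell]$ in $\FF_{\ell}$ and $\FF$. The pullback of $\mathcal{G}[\ell]$ to $\mathcal{Z}$ is \'{e}tale, separated and generically constant, so it is an open subscheme of the constant group scheme $V$. For each point $z \in \mathcal{Z}$, the $\ell$-torsion of the maximal torus of $\mathcal{G}_z$ is thus a subspace $W(z) \subseteq V$, and $W(\gamma z) = \gamma W(z)$. Over a discrete valuation ring, the closure of a subtorus of the generic fiber of a semiabelian scheme is a torus (\cite[I.2.9]{FC}). Therefore
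\begin{equation} \label{eq specialization}
W(z) \subseteq W(z') \quad \text{whenever } z' \text{ is a specialization of } z.
\end{equation}
If $\Gamma$ has a test pair, we call $P \in \PP$ \textit{null} if $W(z)$ is null for the points $z$ above the generic point of $P$.

\begin{lemma} \label{lemma weights}
Suppose that $\Gamma$ has a test pair. Then every $P \in \PP$ has weight at most $C / \ell$, and the set of null divisors has weight at most $C / \ell$.
\end{lemma}

\begin{proof}
Fix $z \in \mathcal{Z}$ above the generic point of $\Delta_i$, with decomposition group $T$. We have $W(z) = X_* \otimes \mu_{\ell}$, where $X_*$ is the cocharacter group of a torus over $K(\Delta_i)$ which does not depend on $\ell$. So $W(z)$ contains a frame $\mathbf{e}$, and a subgroup $T' \subseteq T$ of index at most $C$ acts on $W(z)$ by scalars.

The members of $\PP_i$ correspond to the double cosets $\Gamma \gamma T$, and the weight is the density of the double coset in $\GSp(V)$. Each double coset is a union of at most $C$ sets $\Gamma \gamma T'$. Choose $(\alpha, \beta) \neq (0, 0)$ such that $\alpha I + \beta I'$ vanishes at $\gamma \mathbf{e}$. By (i) it vanishes at $\gamma' \mathbf{e}$ for all $\gamma' \in \Gamma \gamma T'$, so by (ii) this set has density at most $C / \ell$. Likewise, the double cosets of null divisors lie in $\{\gamma : I(\gamma \mathbf{e}) = 0\}$.
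\end{proof}

It is essential in the next proposition that the orders of the poles do not depend on the cover.

\begin{prop} \label{prop functions}
There are integers $b, k \geq 1$, a number $\varepsilon > 0$ and an effective divisor $E$ on $\bar{Y}$, independent of $\ell$ and $\Gamma$, with the following properties.

a) For $\BB \subseteq \PP$, let $R(\BB)$ be the space of $F \in H^0(X, \oo(b \pi^* D))$ such that $\ord_P F \geq \ord_P \pi^* D$ for all $P \in \BB$. If $\wt(\BB) < \varepsilon$ and $s$ is a closed point of $Y \smallsetminus E$, then some $F \in R(\BB)$ is nonzero at some point of $\pi^{-1}(s)$.

b) Label the members of each $\PP_i$ by distinct integers $a_P \in [1, M]$. For all $i$ and $j$ there is a function $\tau_{ij} \in \FF$, with polar divisor at most $k \pi^* \mathrm{div}(u_j)$, such that $\ord_P(\tau_{ij} - a_P) \geq e_P$ for all $P \in \PP_i$.
\end{prop}

\begin{proof}
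For small rational $\eta > 0$, we have $\pi^*(K_{\bar{Y}} + (1 - \eta)\Delta) = K_X + \Delta_{\eta}$ with $\Delta_{\eta}$ effective, and the pair $(X, \Delta_{\eta})$ is klt by \cite[Proposition 5.20]{KM}. The Kawamata--Viehweg theorem shows that $\EE \otimes \mathcal{M}$ has no higher cohomology for any line bundle $\mathcal{M}$ with $\mathcal{M}(-K_{\bar{Y}} - \Delta)$ ample. Since $\EE^{\vee} \otimes \omega_{\bar{Y}} = \pi_* \omega_X$, the same theorem shows that $\EE^{\vee} \otimes \mathcal{M}$ has no higher cohomology when $\mathcal{M}(-K_{\bar{Y}})$ is ample. By Castelnuovo--Mumford regularity, there is a $k$ depending only on $(\bar{Y}, \Delta, \LL)$ such that $\EE \otimes \LL^k$ and $\EE^{\vee} \otimes \LL^k$ are globally generated and $H^1(\EE \otimes \LL^k(-\Delta_i)) = 0$ for all $i$.

Consider the section of $\pi^* \LL^k$ on the scheme $\pi^* \Delta_i$ which equals $a_P u_j^k$ on the connected component supported on $P$. By the vanishing of $H^1$, it extends to $X$. Dividing an extension by $u_j^k$ gives (b).

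As $D$ is big, there are $b$ and an effective $E$ with $\oo(bD) \cong \LL^k(E)$. Then $H^0(\EE(bD))$ generates the $M$-dimensional fiber at $s$. For (a) it is therefore enough to show that $R(\BB)$ has codimension at most $CM \wt(\BB)$ in $H^0(\EE(bD))$.

The divisors in $\BB \cap \PP_i$ define a direct summand of the restriction of $\EE(bD)$ to $(b + 1) m_i \Delta_i$, and $R(\BB)$ is the space of sections which vanish in all these summands. They also define a direct summand $\mathcal{Q}_i$ of $\EE|_{\Delta_i}$, of rank $\rho_i = M \wt(\BB \cap \PP_i)$. The former summand has a filtration with quotients $\mathcal{Q}_i(bD - \nu \Delta_i)$ for $0 \leq \nu < (b + 1) m_i$. Since $\mathcal{Q}_i^{\vee} \otimes \LL^k$ is globally generated, $\mathcal{Q}_i$ embeds in a sum of $\rho_i$ copies of $\LL^k|_{\Delta_i}$. Hence
$$h^0(\mathcal{Q}_i(bD - \nu \Delta_i)) \leq \rho_i \, h^0(\Delta_i, \LL^k(bD - \nu \Delta_i)) \leq C \rho_i,$$
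and we conclude by summing over $i$ and $\nu$.
\end{proof}

We also need to control the coefficients of these functions. Put $w = (u_1 / u_0, \dots, u_r / u_0)$. We call a number \textit{moderate} if its absolute value is at most $\ell^c$. A polynomial over $\zz$ is moderate if its degree and the logarithm of its largest coefficient in absolute value are moderate. An algebraic function $\varphi$ over $\qq(w)$ is moderate if it is a root of a nonzero moderate polynomial in $\zz[w][T]$. Factors of moderate polynomials are moderate, so we may take the minimal polynomial. The notion is unchanged if we permute the $u_j$.

Equivalently, $\varphi$ has moderate degree over $\qq(w)$, and there is a nonzero moderate $a \in \zz[w]$ such that $a\varphi$ is integral over $\zz[w]$ and all its branches are bounded on $\cc^r$ by a moderate power of $2 + \|w\|$. It follows that, within a field of moderate degree, moderate functions are closed under inverses, under sums, products and determinants of moderate size, and under traces and norms to subfields. Each of these operations will be applied a bounded number of times in succession.

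\begin{lemma} \label{lemma moderate}
The space $R(\BB)$ is spanned by moderate functions, and the $\tau_{ij}$ may be chosen moderate.
\end{lemma}

\begin{proof}
Fix a projective embedding of the generic fiber of $A$ and a complete system of addition laws. Near a given $\ell$-torsion point, multiplication by $\ell$ is obtained by composing $O(\log \ell)$ of these laws. The point is thus an isolated solution, over $\overline{\qq(w)}$, of moderate equations in a fixed number of variables. Its coordinates are moderate by the arithmetic B\'{e}zout inequality \cite[\S2]{KPS}. Traces of monomials of moderate degree in these coordinates and a fixed generator of $K(Y)$ span $\FF$ over $\qq(w)$. So $\FF$ has a basis $(\omega_{\nu})$ of moderate functions which are integral over $\zz[w]$.

In both cases we must solve conditions of the form $\ord_P(F - a_P) \geq n_P$, where $P$ runs over all prime divisors of $X$. Here $a_P$ and $n_P$ are moderate integers, which vanish unless $P$ lies over a fixed divisor of $\bar{Y}$. Let $Q \in \zz[w]$ be the product of the discriminant of $(\omega_{\nu})$ and a suitable moderate power of a polynomial vanishing on the affine part of that fixed divisor. Every solution has the form $Q^{-1} \sum p_{\nu} \omega_{\nu}$ with $p_{\nu} \in \qq[w]$. The $p_{\nu}$ are traces of $QF$ against the dual basis, so they have moderate degree. We regard their coefficients as unknowns. The condition at $P$ is automatic unless $P$ lies over an irreducible factor of $Q$ or over the hyperplane at infinity. By Cramer's rule, it suffices to express each remaining condition by linear equations over $\zz$ whose coefficients have moderate logarithms.

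After permuting the $u_j$, we may assume that $P$ lies over an irreducible moderate polynomial which involves $w_1$. Let $\alpha$ be a root of this polynomial over $\kappa = \qq(w_2, \dots, w_r)$. The valuation $\ord_P$ is induced by an embedding $\FF \hookrightarrow \kappa'((t))$ with $w_1 = \alpha + t^{e_P}$, where $\kappa' / \kappa$ has moderate degree. If $\varphi \in \FF$ is moderate, then for some moderate $B$ the function $t^B \varphi$ is a power series and is moderate in the variables $t, w_2, \dots, w_r$. Implicit differentiation shows that its $t$-derivatives of moderate order are moderate. So are their values at $t = 0$, as one sees by putting $t = 0$ in their minimal polynomials. Thus the Laurent coefficients of $\varphi$ of moderate index are moderate.

The condition at $P$ is now a system of linear equations with moderate coefficients in $\kappa'$. To obtain equivalent equations over $\zz$, multiply by monomials of degree at most $[\kappa' : \kappa]$ in these coefficients, take traces to $\kappa$, clear denominators, and compare coefficients in $w_2, \dots, w_r$.
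\end{proof}

For any point $s$ of the scheme $Y$, choose a point of $\mathcal{Z}$ above it. This identifies $V$ with $A_s[\ell]$, and the decomposition group $\Gamma_s$ with the Galois image on $A_s[\ell]$. If $\Gamma = \Gamma_s$, the image $\tilde{s} \in X$ of the chosen point has residue field $K(s)$.

\begin{lemma} \label{lemma null}
Suppose that the $\ell$-adic Galois image at $s$ is not open. Take $\Gamma = \Gamma_s$, with the test pair of Proposition \ref{prop test pair}. If the center on $\mathcal{X}$ of a discrete valuation of $K(\tilde{s})$ lies in the closure of $P \in \PP$, then $P$ is null.
\end{lemma}

\begin{proof}
Extend the valuation to $K(s)(A_s[\ell])$, and let $z'$ be its center on $\mathcal{Z}$. Then $W(z')$ is a toric part of $A_s[\ell]$, so it is null. Since $\mathcal{X} = \mathcal{Z} / \Gamma$, the point $z'$ is a specialization of a point above the generic point of $P$. Now apply (\ref{eq specialization}).
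\end{proof}

\begin{prop} \label{prop Runge}
Let $s \in Y \smallsetminus E$ be an exceptional closed point of degree $d$ over $K$. Let $\ell \nmid S$ be a prime with $\ell \geq Cd$, and take $\Gamma = \Gamma_s$. Then either $h(s) \leq \ell^c$, or there is a moderate function $F \in \FF$, regular over $Y$, which vanishes at $\tilde{s}$ but not on all of $\pi^{-1}(s)$.
\end{prop}

\begin{proof}
We normalize the absolute values of $K(s)$ to extend those of $\qq$. Call a place \textit{bad} if it is archimedean or divides $S\ell$. There are at most $Cd$ bad places. For each bad place $v$, choose $j = j(v)$ such that $|u_j(s)|_v$ is maximal, and for each $i$ choose $P_{i, v} \in \PP_i$ minimizing $|\tau_{ij}(\tilde{s}) - a_P|_v$. By the triangle inequality,
\begin{equation} \label{eq labels}
|\tau_{ij}(\tilde{s}) - a_P|_v \geq 1 / (2M) \quad \text{for all } P \in \PP_i \smallsetminus \{P_{i, v}\}.
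\end{equation}
Let $\BB$ consist of the null divisors and all the $P_{i, v}$. By Lemma \ref{lemma weights} its weight is $O(d / \ell)$, which is less than $\varepsilon$ if the constant in the statement is large enough. Proposition \ref{prop functions} and Lemma \ref{lemma moderate} give a moderate $F \in R(\BB)$ which does not vanish on all of $\pi^{-1}(s)$. The functions $F x_{\nu}$, for $0 \leq \nu \leq n$, have poles only along members of $\PP \smallsetminus \BB$. We bound their values at $\tilde{s}$.

Let $v$ be bad and $j = j(v)$. The function
$$G = F x_{\nu} \prod_i \prod_{P \in \PP_i \smallsetminus \BB} (\tau_{ij} - a_P)^{(b + 1) m_i}$$
is moderate and has no poles over the chart $u_j \neq 0$. Its minimal polynomial over $\zz[u_0 / u_j, \dots, u_r / u_j]$ therefore has constant leading coefficient. All the coordinates $u_{j'} / u_j$ have absolute value at most $1$ at $s$, so $\log |G(\tilde{s})|_v \leq \ell^c$. By (\ref{eq labels}) we get $\log |F x_{\nu}(\tilde{s})|_v \leq \ell^c$.

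For the other places, let $a \geq 1$ be the product of the contents of the leading coefficients of the minimal polynomials of the $F x_{\nu}$. Then $\log a \leq \ell^c$. The vertical prime divisors of $\mathcal{X}$ lie over Gauss valuations of $\qq(w)$, so $a F x_{\nu}$ has no vertical poles. If $v$ is not bad, Lemma \ref{lemma null} shows that the reduction of $\tilde{s}$ at $v$ lies on no horizontal pole either. As $\mathcal{X}$ is normal, $|a F x_{\nu}(\tilde{s})|_v \leq 1$.

Summing over all places with the usual weights $n_v = [K(s)_v : \qq_v] / [K(s) : \qq]$, we obtain
$$\sum_v n_v \Big( \log |F(\tilde{s})|_v + \log \max_{\nu} |x_{\nu}(s)|_v \Big) \leq \ell^c.$$
If $F(\tilde{s}) \neq 0$, the left side equals $h(s)$ by the product formula.
\end{proof}

\section{Bounding the heights of exceptional points} \label{S4}

The monodromy of an irreducible subvariety will mean that of its smooth locus. It is infinite in positive dimension. Indeed, $x$ has a pole at some puncture of any curve in $Y$, and the local monodromy there is $1 + N$ with $N \neq 0$ and $N^2 = 0$.

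\begin{lemma} \label{lemma curves}
The curves in $Y_{\bar{K}}$ whose monodromy is not big are all contained in one proper closed subset $Y_1 \subset Y$.
\end{lemma}

\begin{proof}
Fix a prime $\ell \nmid S$ so large that the bound in Lemma \ref{lemma weights} is less than $\varepsilon$. For each of the finitely many pairs $(\Gamma, \BB)$ with $\wt(\BB) < \varepsilon$, choose a nonzero $F \in R(\BB)$. Let $Y_1$ be the union of the zero sets in $Y$ of the norms of these functions.

Let $s \in Y$ be the image of the generic point of a curve whose monodromy is not big. The $\ell$-adic image at $s$ normalizes the closure of this infinite monodromy group, so it is not open, because $\fsp_{2g}$ is simple. Take $\Gamma = \Gamma_s$, and let $\BB$ be the set of null divisors. By Lemma \ref{lemma null}, the elements $F x_{\nu}(\tilde{s})$ have no poles at any place of $K(s)$ trivial on $K$. Hence they are constants. Since $x$ is not constant on the curve, $F(\tilde{s}) = 0$, and so $s \in Y_1$.
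\end{proof}

Let $\theta$ be a generator of $K(Y)$ over $\qq(w)$ which is integral over $\zz[w]$. Choose a nonzero multiple $Q \in \zz[w]$ of its discriminant such that the open set $U = \{u_0 \neq 0, \ Q(w) \neq 0\}$ of $\bar{Y}$ is contained in $Y \smallsetminus (E \cup Y_1)$. Then $\oo(U) = \qq[w, Q^{-1}, \theta]$, and $(w, \theta)$ identifies $U_{\bar{K}}$ with an open subset of a hypersurface in $\aff^{r + 1}$. We measure degrees in this embedding.

\begin{lemma} \label{lemma approximation}
Let $Y' \subseteq U_{\bar{K}}$ be irreducible and closed, of positive dimension and degree $\delta$. There is a positive integer $a$ with $\log a \leq (2\delta)^c$ such that the monodromy of $Y'$ surjects onto $\Sp_{2g}(\ff_{\ell})$ for every prime $\ell \nmid a$.
\end{lemma}

\begin{proof}
Taking a general linear section, we may assume that $Y'$ is a curve. Its monodromy is big by Lemma \ref{lemma curves}.

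Cover $U(\cc)$ once and for all by finitely many simply connected semialgebraic open sets, and trivialize the homology of the fibers over each. Only finitely many transition matrices occur. A general linear function makes $Y'(\cc)$, minus finitely many points, an unramified covering of degree $\delta$ of $\cc \smallsetminus \Sigma$, where $\# \Sigma \leq (2\delta)^c$. The space $\cc \smallsetminus \Sigma$ deformation retracts onto a graph made of at most $(2\delta)^c$ line segments. The inverse image of this graph has at most $(2\delta)^c$ edges, each an arc of a real algebraic curve of degree at most $(2\delta)^c$. By B\'{e}zout's theorem, each edge can be cut into at most $(2\delta)^c$ pieces, each lying in one of our open sets. It follows that the monodromy group has generators whose entries are bounded by $\exp((2\delta)^c)$, and we may include among them a loop around each puncture.

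One of these generators is $1 + N$ with $N \neq 0$ and $N^2 = 0$. Put $m = \dim \Sp_{2g}$. The conjugates of $N$ span $\fsp_{2g}(\qq)$, and conjugates by words of length less than $m$ already do so. Thus the monodromy group contains elements $1 + N_1, \dots, 1 + N_m$, where the $N_j$ are linearly independent and of square zero, with entries bounded by $\exp((2\delta)^c)$. Let $a$ be the absolute value of a nonzero maximal minor of $(N_1, \dots, N_m)$.

If $\ell \nmid a$, the map $(t_j) \mapsto \prod_j (1 + t_j N_j)$ on $\aff^m_{\ff_{\ell}}$ has bounded degree and is unramified at $0$. For $\ell \geq C$ it is unramified at half of the rational points at least. Such points are isolated in their fibers, so by B\'{e}zout's theorem the image has at least $\ell^m / C$ elements. Hence the monodromy modulo $\ell$ has index at most $C$. But $\Sp_{2g}(\ff_{\ell})$ is generated by elements of order $\ell$, so it has no proper subgroup of index less than $\ell$. It remains to multiply $a$ by the primes below $C$.
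\end{proof}

\begin{prop} \label{prop height}
Every exceptional point $s \in U(\bar{K})$ of degree $d$ over $K$ satisfies $h(s) \leq (2d)^c$.
\end{prop}

\begin{proof}
We construct polynomials $R_1, \dots, R_r$ over $\zz$ in the coordinates $(w, \theta)$ which vanish at $s$ and have degree and logarithmic height at most $(2d)^c$. They will have the property that, for each $j$, every component through $s$ of $\{R_1 = \dots = R_j = 0\} \subseteq U_{\bar{K}}$ has dimension $r - j$.

Suppose that $R_1, \dots, R_j$ have been found, with $0 \leq j < r$. The components $Y'$ through $s$ have total degree at most $(2d)^c$. Let $a$ be the product of the integers attached to them by Lemma \ref{lemma approximation}, so that $\log a \leq (2d)^c$. The fields $K(\mu_{\ell})$ with $\ell \nmid S$ are linearly disjoint over $K$, so $K(s) \cap K(\mu_{\ell}) \neq K$ for at most $\log_2 d$ of these primes. By Chebyshev's estimates, there is a prime $\ell \nmid aS$ with $Cd \leq \ell \leq (2d)^c$ and $K(s) \cap K(\mu_{\ell}) = K$.

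Apply Proposition \ref{prop Runge}. If $h(s) \leq \ell^c$, we are done. Otherwise we obtain a function $F$. We have $\chi(\Gamma_s) = \ff_{\ell}^{\times}$, so $\Sp(V)$ acts transitively on $\Gamma_s \backslash \GSp(V)$. Since $\ell \nmid a$, the \'{e}tale cover $\pi^{-1}(Y')$ of each $Y'$ is therefore irreducible. It contains the whole geometric fiber over $s$, so $F$ does not vanish identically on it. Consequently the norm of $F$ to $K(Y)$ vanishes at $s$ but does not vanish identically on any $Y'$. This norm is a moderate element of $\qq[w, Q^{-1}, \theta]$, and its coefficients in the basis of powers of $\theta$ are moderate, as one sees by taking traces. Clearing denominators gives $R_{j + 1}$.

After $r$ steps, $s$ is an isolated solution of $R_1 = \dots = R_r = 0$ on a fixed hypersurface. The arithmetic B\'{e}zout inequality \cite[\S2]{KPS} bounds the height of $(w, \theta)(s)$, and hence $h(s)$, by $(2d)^c$.
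\end{proof}

\section{Counting points of the Hodge locus} \label{S5}

For a lattice or vector space $\Lambda$, put $\mathsf{T}(\Lambda) = \End(\Lambda) \oplus \End(\End(\Lambda))$. Since $x$ is quasi-finite, the usual comparison of Faltings and Weil heights gives $h_F(A_s) \leq C(h(s) + 1)$ on $U$. By Proposition \ref{prop height}, a point $s \in U(\bar{K})$ of degree $d$ in the Hodge locus therefore satisfies
\begin{equation} \label{eq Faltings}
h_F(A_s) \leq (2d)^c.
\end{equation}

We will use three estimates for a principally polarized abelian variety $B$ over a number field $L$. Each of the following is bounded by a polynomial in $[L : \qq]$ and $\max\{1, h_F(B)\}$ which depends only on $\dim B$:

(i) the discriminant of $\End(B)$ for the Rosati form (\cite{MW}, including \S6);

(ii) the least degree of an $L$-isogeny from $B$ to any abelian variety $L$-isogenous to it (\cite[Th\'{e}or\`{e}me 1.4]{GR});

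(iii) the entries of a Siegel reduced period matrix of $B$ at any complex place (the matrix lemma; see \cite{Aut}).

The next lemma turns (i) and (ii) into a bound for a Hodge class. Invariant theory is used for a related purpose in \cite{RY}.

\begin{lemma} \label{lemma tensor}
Let $s \in U(\bar{K})$ be a point of degree $d$ in the Hodge locus, and put $\Lambda = H_1(A_s(\cc), \zz)$. There is a Hodge class $\xi \in \mathsf{T}(\Lambda)$ of Hodge norm at most $(2d)^c$ whose annihilator in $\fsp(\Lambda_{\cc})^{-1, 1}$ has codimension at least $g - 1$.
\end{lemma}

\begin{proof}
We identify $\fsp(\Lambda_{\cc})^{-1, 1}$ with $\mathrm{Sym}^2 \Lambda^{-1, 0}$.

Suppose first that $\End(A_s) \neq \zz$. The Rosati form is integral and positive definite. So (i), (\ref{eq Faltings}) and Minkowski's theorem give a nonscalar endomorphism $\xi$ of norm at most $(2d)^c$. Replacing it by $\xi + \xi^{\dagger}$ or $\xi - \xi^{\dagger}$, we may assume that $\xi^{\dagger} = \pm \xi$. Diagonalize $\xi$ on $\Lambda^{-1, 0}$, with eigenvectors $v_j$ and eigenvalues $\alpha_j$. The annihilator is spanned by monomials $v_j v_k$. If $\xi^{\dagger} = \xi$, these are the monomials with $\alpha_j = \alpha_k$. The $\alpha_j$ are real and not all equal, so at least $g - 1$ monomials are missing. If $\xi^{\dagger} = -\xi$, they are the monomials with $\alpha_j + \alpha_k = 0$. We may assume that $\alpha_1 \neq 0$, and then for each $k$ one of $v_1 v_k$ and $v_k^2$ is missing.

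Now suppose that $\End(A_s) = \zz$. The Lie algebra $\fh$ of the Hodge group is semisimple, absolutely irreducible and different from $\fsp(\Lambda_{\qq})$. The projection $\Pi$ of \S\ref{S2} is a rational Hodge class. It has bounded norm, since it is also an orthogonal projection for the Hodge metric. Its annihilator in $\fsp(\Lambda_{\cc})$ normalizes $\fh_{\cc}$ and so equals $\fh_{\cc}$. By Lemma \ref{lemma transvection}, $\fh^{-1, 1}$ meets the $g$-dimensional cone of squares only in $0$, so it has codimension at least $g$. It remains to bound the denominator of $\Pi$.

Let $O_{\ell} \subseteq \End(T_{\ell}(A_s))$ be the $\zz_{\ell}$-span of $G_{\ell, s}$. By Faltings' theorems it has finite index, equal to $1$ for almost all $\ell$. We regard $\End(T_{\ell}(A_s))$, with Galois acting by left multiplication, as the Tate module of $A_s^{2g}$. The $O_{\ell}$ are then the Tate modules of an abelian variety $B$ isogenous to $A_s^{2g}$ over $K(s)$. By (ii), there is an isogeny $A_s^{2g} \to B$ of degree $\delta \leq (2d)^c$. It commutes with Galois, so it acts on Tate modules by a right multiplication. Its image is thus a left ideal of $\End(T_{\ell}(A_s))$ which lies in $O_{\ell}$ and contains $\delta$. Hence
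\begin{equation} \label{eq order}
\delta \, \End(T_{\ell}(A_s)) \subseteq O_{\ell} \quad \text{for all } \ell.
\end{equation}

Let $H$ be the normalizer of $\fh$ in $\GL_{2g}$. It is a reductive group, and $G_{\ell, s} \subset H(\qq_{\ell})$ because Hodge classes are absolutely Hodge \cite{DelHodge}. For any reductive subgroup $H \subseteq \GL_{2g}$, the map of quotients by simultaneous conjugation $H^2 /\!\!/ H \to \GL_{2g}^2 /\!\!/ \GL_{2g}$ is finite (\cite{Vin}; see also \cite[Theorem 1.1]{Mar}). The invariant function $\tr(\Pi(\gamma) \gamma')$ on $H^2$ is therefore integral over the $\qq$-algebra generated by the traces of words in $\gamma^{\pm 1}$ and $\gamma'^{\pm 1}$. Geometrically there are only finitely many conjugacy classes of semisimple subalgebras $\fh$. So there is an integer $a \geq 1$, depending only on $g$, such that $a \tr(\Pi(\gamma) \gamma')$ is integral over the ring generated by these traces. In particular it lies in $\zz_{\ell}$ for $\gamma, \gamma' \in G_{\ell, s}$. By bilinearity and (\ref{eq order}), the form $a \delta^2 \tr(\Pi(\cdot) \, \cdot)$ is integral on $\End(\Lambda)$. This lattice is self-dual for the trace form, so we may take $\xi = a \delta^2 \Pi$.
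\end{proof}

Let $p : \mathbb{H}_g \to \mathcal{A}_g(\cc)$ be the uniformization, $\check{\mathbb{H}}_g$ the compact dual, and $\mathfrak{F}$ Siegel's fundamental domain. The restriction $p|_{\mathfrak{F}}$ is definable in $\rr_{\mathrm{an}, \exp}$ by \cite{PS}. We quote two more results.

The counting theorem \cite[Corollary 7.2]{HP} says the following. Let $Z \subset \rr^m \times \rr^{m'}$ be definable and let $\eta > 0$. There is a constant $C$ such that, if the points of $Z$ with integral first coordinate of size at most $T$ have more than $CT^{\eta}$ different second coordinates, then $Z$ contains a continuous definable path whose first coordinate is semialgebraic and whose second coordinate is not constant.

The Ax--Schanuel theorem \cite[Theorem 1.1]{MPT} has the following consequence. Let $\mathcal{W} \subset \check{\mathbb{H}}_g$ and $\mathcal{V} \subset \mathcal{A}_g$ be closed algebraic subsets with $\dim \mathcal{W} + \dim \mathcal{V} \leq \dim \mathcal{A}_g$. Then every positive-dimensional analytic component of $\mathcal{W} \cap p^{-1}(\mathcal{V})$ maps into a proper weakly special subvariety. As $\fsp_{2g}$ is simple, it maps into a proper special subvariety.

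\begin{prop} \label{prop finite}
If $r \leq g - 2$, then the Hodge locus meets $U(\cc)$ in a finite set.
\end{prop}

\begin{proof}
Let $\mu : U \to \mathcal{A}_g$ be the moduli map. Every curve in $U_{\bar{K}}$ has big monodromy. Hence $\mu$ is quasi-finite, and the inverse image of any proper special subvariety is a finite set of algebraic points. By Proposition \ref{prop height} and Northcott's theorem, it suffices to bound the degree $d$ of a point $s \in U(\bar{K})$ in the Hodge locus.

For $\tau \in \check{\mathbb{H}}_g$, let $\mathrm{Fil}_{\tau}$ be the induced filtration of $\mathsf{T}(\cc^{2g})$. Let $\mathcal{I}$ be the set of pairs $(\xi, \tau)$ such that $\xi \in \mathrm{Fil}^0_{\tau}$ and the set $\{\tau' : \xi \in \mathrm{Fil}^0_{\tau'}\}$ has codimension at least $g - 1$ at $\tau$. It is locally closed in the Zariski topology. Consider the definable set
$$Z = \{(\xi, \tau) \in \mathcal{I} \ : \ \xi \in \mathsf{T}(\rr^{2g}), \ \tau \in \mathfrak{F}, \ p(\tau) \in \mu(U(\cc))\}.$$

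The $d$ conjugates of $s$ over $K$ all lie in the Hodge locus, by \cite{DelHodge}, and they give at least $d / C$ points $\tau \in \mathfrak{F}$. For each of them, Lemma \ref{lemma tensor} gives a class $\xi \in \mathsf{T}(\zz^{2g})$. Its annihilator in $\fsp^{-1, 1}$ is the tangent space at $\tau$ to the locus $\xi \in \mathrm{Fil}^0$, so $(\xi, \tau) \in Z$. By (iii) and (\ref{eq Faltings}), the Hodge norm at $\tau$ and the Euclidean norm differ by a factor of at most $(2d)^c$. So the coordinates of $\xi$ are at most $(2d)^c$.

If $d$ is large, the counting theorem with $\eta = 1 / (2c)$ gives a path in $Z$. Its first coordinate lies in a complex algebraic set $\Theta$ of dimension at most $1$. Let $\mathcal{W}$ be the Zariski closure of the projection of $\mathcal{I} \cap (\Theta \times \check{\mathbb{H}}_g)$ to $\check{\mathbb{H}}_g$. It has codimension at least $g - 2 \geq r$. Let $\mathcal{V}$ be the closure of $\mu(U)$. The second coordinate of the path is a nonconstant path in $\mathcal{W} \cap p^{-1}(\mathcal{V})$, so some analytic component contains infinitely many of its points. By the Ax--Schanuel theorem, a proper special subvariety then contains infinitely many points of $\mu(U(\cc))$. This contradicts the first paragraph of the proof.
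\end{proof}

\begin{proof}[Proof (of Theorem \ref{thm main1})]
We use induction on $r$. Propositions \ref{prop height} and \ref{prop finite} deal with a dense open subset of $Y$. After enlarging $K$, decompose its complement into finitely many smooth, geometrically irreducible, locally closed subvarieties $Y'$. Those of dimension $0$ affect neither statement. To those with big monodromy we apply the induction hypothesis.

On any other $Y'$ the monodromy is infinite and not Zariski dense. The identity component of its Zariski closure is normal in the generic Mumford--Tate group of $Y'$, by \cite{AndMT}, so that group is not $\GSp_{2g}$. Thus the closure of $Y'$ lies in the Hodge locus, and we add it to $Y_0$. This proves (a). When $r \leq g - 2$, it also shows that the Hodge locus is the union of $Y_0$ and a finite set, which proves (b).
\end{proof}

\section{Hyperelliptic families with many parameters} \label{S6}

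In Theorem \ref{thm main2}, the right side of (\ref{eq family}) has degree at least $9r - 2 \geq 2r + 5$, so $g \geq r + 2$. That theorem is therefore a consequence of Theorem \ref{thm main1} and the following proposition.

\begin{prop} \label{prop hyperelliptic}
Assume the hypotheses of Theorem \ref{thm main2}, but allow $\psi$ to be any nonconstant polynomial. Then the family (\ref{eq family}) has big monodromy and toric rank at least $\deg \psi$ at infinity.
\end{prop}

\begin{proof}
For the monodromy we compute with vanishing cycles modulo $2$, as in \cite[\S2]{Yel}. Classes in $H_1$ with coefficients in $\ff_2$ are represented by sets of branch points of even cardinality, and the pairing is the parity of the intersection. The vanishing cycle of a collision of two branch points is represented by that pair. Let $\mathfrak{g}$ be the complex Lie algebra of the Zariski closure of the monodromy group. It is semisimple by Deligne's theorem.

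Let $a$ be a root of $f_0$. Along the divisor $\lambda_i = \psi(a)$, one root $\rho$ of $\psi - \lambda_i$ meets $a$, and in general there is no other collision. So $\mathfrak{g}$ contains $N_e$ for an integral class $e = e_{a, \rho}$ which reduces to $\{a, \rho\}$. The monodromy permutes the roots of $\psi - \lambda_i$ transitively, so there is such a class for every $a$ and every moving root $\rho$. Decompose the complex homology into irreducible $\mathfrak{g}$-modules. As $N_e$ has rank $1$, each $e_{a, \rho}$ lies in a single summand. Two of these classes whose pairs share exactly one point have odd pairing, so all of them lie in the same summand $V_1$.

Let $\beta$ be a root of $f_1$. Along $\lambda_1 = \beta$, each root $\sigma$ of $\psi - \beta$ meets one root $\rho_{\sigma}$ of $\psi - \lambda_1$. So $\mathfrak{g}$ contains $\sum_{\sigma} N_{e_{\sigma}}$, where $e_{\sigma}$ reduces to $\{\sigma, \rho_{\sigma}\}$. Applying this element to $e_{a, \rho_{\sigma}}$ gives an integral class in $V_1$ which reduces to $\{\sigma, \rho_{\sigma}\}$. The pairs found so far form a connected graph on the finite branch points, so they span the homology modulo $2$. Hence $V_1$ is the whole space, and $\mathfrak{g} = \fsp_{2g}$ by Lemma \ref{lemma transvection}.

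For the second claim, put
$$\Phi = \prod_{i = 1}^r \Phi_i, \qquad \Phi_i = \frac{\prod_{k \neq i} (\lambda_i - \lambda_k)}{f_1(\lambda_i)}.$$
This is a unit on $Y$, so $(\Phi, \Phi \lambda_1, \dots, \Phi \lambda_r)$ is an injective morphism to $\aff^{r + 1}$. Let $\lambda \in Y(\bar{K}((z)))$, and let $v$ be the valuation. Say that $\lambda$ has a \textit{simple collision} if, for some root $\beta$ of $f_1$ and some $i$, the number $v(\lambda_i - \beta)$ is positive and exceeds $v(\lambda_k - \beta)$ for all $k \neq i$.

Suppose that there is no simple collision, and put $n_i = \max\{0, -v(\lambda_i)\}$. If $v(\lambda_i - \beta) > 0$, there is some $k \neq i$ with $v(\lambda_i - \lambda_k) \geq v(\lambda_i - \beta) = v(f_1(\lambda_i))$. If there is no such $\beta$, then $v(f_1(\lambda_i)) = -n_i \deg f_1$. In both cases $v(\Phi_i) \geq n_i \deg f_1 - \sum_{k \neq i} (n_i + n_k)$. Therefore
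$$v(\Phi) \geq (\deg f_1 - 2r + 2) \sum_i n_i \geq \sum_i n_i,$$
and none of $\Phi, \Phi \lambda_1, \dots, \Phi \lambda_r$ has a pole.

Suppose instead that there is a simple collision. For each of the $\deg \psi$ roots $\sigma$ of $\psi - \beta$, some disc contains $\sigma$, one root of $\psi - \lambda_i$, and no other branch point. In the stable model of the marked line, these pairs lie on $\deg \psi$ different end components. In the corresponding semistable double cover, each end component is covered by an irreducible curve which meets the rest of the special fiber in two points. What remains after removing these curves is connected, since it is ramified at the roots of $f_0$. The dual graph therefore has first Betti number at least $\deg \psi$, and this number is the toric rank.
\end{proof}

\section{A partial result for toric rank one} \label{S7}

Three independent vanishing cycles were needed because a single endomorphism fixed by the Rosati involution gives no test pair on fewer vectors. If there are more endomorphisms, one vanishing cycle is enough.

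\begin{thm} \label{thm rank one}
Suppose that $A \to Y$ has big monodromy and toric rank at least $1$ at infinity, and that $r \leq g - 2$. Then the points $s \in Y(\cc)$ for which $\{\phi \in \End(A_s) : \phi^{\dagger} = -\phi\}$ has rank at least $2$ are not Zariski dense.
\end{thm}

\begin{proof}
We repeat the proof of Proposition \ref{prop finite} for these points, with two changes.

First, a frame is now a single nonzero vector $e$. Take $\phi$ and $\phi'$ in a basis of the displayed lattice, which is saturated in $\End(A_s)$. For odd $\ell$, the quadratic forms $I = \langle \phi e, e \rangle$ and $I' = \langle \phi' e, e \rangle$ on $A_s[\ell]$ are linearly independent and vanish on all toric parts. They form a test pair, which replaces Proposition \ref{prop test pair}.

Second, we need a different proof of Lemma \ref{lemma curves}. As in the proof of Theorem \ref{thm main1}, a curve whose monodromy is not big lies in the Hodge locus and has nonconstant moduli. Proper special subvarieties of $\mathcal{A}_g$ have codimension at least $g - 1 > r$, so such a curve lies in the atypical Hodge locus of positive period dimension. That locus is not Zariski dense when the adjoint generic Mumford--Tate group is simple, by \cite[Theorem 3.1]{BKU}.

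With these changes, the arguments of \S\S\ref{S3}--\ref{S5} show that only finitely many of the points in question lie in $U$.
\end{proof}

By Proposition \ref{prop hyperelliptic}, this applies to the Jacobians of $y^2 = f(x)(x - \lambda_1) \cdots (x - \lambda_r)$ for any squarefree $f \in K[x]$ of degree at least $\max\{2r, r + 5\}$. For example, outside a proper closed subset of $\cc^r$, no such Jacobian contains a CM abelian subvariety of dimension at least $2$ or has a nonzero isogeny factor of the form $B^3$.

\begin{thebibliography}{99}

\bibitem{AndG} Y. Andr\'{e}, \textit{$G$-functions and geometry}, Vieweg, 1989.

\bibitem{AndMT} Y. Andr\'{e}, Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part, \textit{Compositio Math.} 82 (1992).

\bibitem{Aut} P. Autissier, Un lemme matriciel effectif pour les vari\'{e}t\'{e}s ab\'{e}liennes, \textit{Math. Z.} 273 (2013).

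\bibitem{BKU} G. Baldi, B. Klingler and E. Ullmo, On the distribution of the Hodge locus, \textit{Invent. Math.} 235 (2024).

\bibitem{BP} Yu. Bilu and P. Parent, Serre's uniformity problem in the split Cartan case, \textit{Ann. of Math.} 173 (2011).

\bibitem{Bom} E. Bombieri, On Weil's ``th\'{e}or\`{e}me de d\'{e}composition'', \textit{Amer. J. Math.} 105 (1983).

\bibitem{CT} A. Cadoret and A. Tamagawa, A uniform open image theorem for $\ell$-adic representations, I and II, \textit{Duke Math. J.} 161 (2012) and 162 (2013).

\bibitem{DO} C. Daw and M. Orr, The large Galois orbits conjecture under multiplicative degeneration, arXiv:2306.13463.

\bibitem{DelWeil} P. Deligne, La conjecture de Weil, I, \textit{Publ. Math. IH\'{E}S} 43 (1974).

\bibitem{DelHodge} P. Deligne, Hodge cycles on abelian varieties, in Lecture Notes in Math. 900, Springer, 1982.

\bibitem{FC} G. Faltings and C.-L. Chai, \textit{Degeneration of abelian varieties}, Springer, 1990.

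\bibitem{FW} G. Faltings, G. W\"{u}stholz et al., \textit{Rational points}, 3rd ed., Vieweg, 1992.

\bibitem{GR} \'{E}. Gaudron and G. R\'{e}mond, Polarisations et isog\'{e}nies, \textit{Duke Math. J.} 163 (2014).

\bibitem{Gen} \textit{Generic Zilber--Pink for Shimura varieties}, arXiv:2612.22702.

\bibitem{SGA7} A. Grothendieck, \textit{Groupes de monodromie en g\'{e}om\'{e}trie alg\'{e}brique} (SGA 7 I), Lecture Notes in Math. 288, Springer, 1972.

\bibitem{HP} P. Habegger and J. Pila, O-minimality and certain atypical intersections, \textit{Ann. Sci. \'{E}c. Norm. Sup\'{e}r.} 49 (2016).

\bibitem{KM} J. Koll\'{a}r and S. Mori, \textit{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem{KPS} T. Krick, L. M. Pardo and M. Sombra, Sharp estimates for the arithmetic Nullstellensatz, \textit{Duke Math. J.} 109 (2001).

\bibitem{LP} M. Larsen and R. Pink, Abelian varieties, $\ell$-adic representations, and $\ell$-independence, \textit{Math. Ann.} 302 (1995).

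\bibitem{LeF} S. Le Fourn, A tubular variant of Runge's method in all dimensions, with applications to integral points on Siegel modular varieties, \textit{Algebra Number Theory} 13 (2019).

\bibitem{Lev} A. Levin, Variations on a theme of Runge: effective determination of integral points on certain varieties, \textit{J. Th\'{e}or. Nombres Bordeaux} 20 (2008).

\bibitem{Mar} B. Martin, Reductive subgroups of reductive groups in nonzero characteristic, \textit{J. Algebra} 262 (2003).

\bibitem{MW} D. Masser and G. W\"{u}stholz, Endomorphism estimates for abelian varieties, \textit{Math. Z.} 215 (1994).

\bibitem{MVW} C. Matthews, L. Vaserstein and B. Weisfeiler, Congruence properties of Zariski-dense subgroups, I, \textit{Proc. London Math. Soc.} 48 (1984).

\bibitem{MPT} N. Mok, J. Pila and J. Tsimerman, Ax--Schanuel for Shimura varieties, \textit{Ann. of Math.} 189 (2019).

\bibitem{OAI} OpenAI, Elliptic squares and Zilber--Pink for curves in $\mathcal{A}_2$, preprint, 2026, github.com/openai/math.

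\bibitem{Pap} G. Papas, The Zilber--Pink conjecture for curves in $Y(1)^3$, arXiv:2611.39180.

\bibitem{PS} Y. Peterzil and S. Starchenko, Definability of restricted theta functions and families of abelian varieties, \textit{Duke Math. J.} 162 (2013).

\bibitem{PZ} J. Pila and U. Zannier, Rational points in periodic analytic sets and the Manin--Mumford conjecture, \textit{Rend. Lincei Mat. Appl.} 19 (2008).

\bibitem{PinkMT} R. Pink, $\ell$-adic algebraic monodromy groups, cocharacters, and the Mumford--Tate conjecture, \textit{J. Reine Angew. Math.} 495 (1998).

\bibitem{PinkZP} R. Pink, A common generalization of the conjectures of Andr\'{e}--Oort, Manin--Mumford, and Mordell--Lang, preprint, 2005.

\bibitem{RY} R. Richard and A. Yafaev, Generalised Andr\'{e}--Pink--Zannier conjecture for Shimura varieties of abelian type, \textit{Publ. Math. IH\'{E}S} 141 (2025).

\bibitem{Sil} A. Silverberg, Fields of definition for homomorphisms of abelian varieties, \textit{J. Pure Appl. Algebra} 77 (1992).

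\bibitem{Tsi} J. Tsimerman, The Andr\'{e}--Oort conjecture for $\mathcal{A}_g$, \textit{Ann. of Math.} 187 (2018).

\bibitem{Tur} G. C. Turcas, On Serre's uniformity question and the Bombieri--Lang conjecture, arXiv:2612.13015.

\bibitem{Urb} D. Urbanik, Geometric $G$-functions and atypicality, arXiv:2301.01857.

\bibitem{Vin} E. B. Vinberg, On invariants of a set of matrices, \textit{J. Lie Theory} 6 (1996).

\bibitem{Yel} J. Yelton, Boundedness results for $2$-adic Galois images associated to hyperelliptic Jacobians, arXiv:1703.10917.

\bibitem{Zar1} Yu. G. Zarhin, Families of absolutely simple hyperelliptic jacobians, arXiv:0804.4264.

\bibitem{Zar2} Yu. G. Zarhin, Two-dimensional families of hyperelliptic jacobians with big monodromy, arXiv:1310.6532.

\end{thebibliography}

\end{document}
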